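\documentclass{article}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\p}{\partial}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\title{Milnor Spheres, Cotangent Bundles and the Uniqueness of Entire Grauert Tubes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

A compact real-analytic Riemannian manifold has a preferred complexification, and one would like to know how much of the manifold can be read off from it. We consider the case in which the complexification is as large as possible and the manifold is a homotopy sphere. The question is then whether complex geometry, or just symplectic geometry, can tell an exotic sphere from the standard one.

Let $(M,g)$ be compact and real-analytic, of dimension $n$, and write $\rho$ for the length function on $TM$. By Guillemin and Stenzel \cite{gs} and Lempert and Sz\H{o}ke \cite{ls}, for small $r$ there is exactly one complex structure on $\{\rho<r\}$ in which the map $s+it\mapsto t\dot\gamma(s)$ is holomorphic for every geodesic $\gamma$. This is the Grauert tube of radius $r$. The function $\rho^2$ is strictly plurisubharmonic, and up to a constant its K\"ahler form is the canonical symplectic form of $T^*M\cong TM$.

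The tube is called entire if we can take $r=\infty$. The round sphere has an entire tube, namely the affine quadric. So do compact Lie groups with bi-invariant metrics \cite{szo}, and their quotients by free isometric actions of compact groups \cite{agu}. One such quotient is the exotic $7$-sphere of Gromoll and Meyer \cite{gm}.

Burns and Hind \cite{bh} proved that a tube of given finite radius determines $(M,g)$ up to isometry. As they point out, this fails for entire tubes. For instance, all flat $n$-tori give $(\C^*)^n$. One step of their argument does survive: by Eliashberg and Gromov \cite{eg}, the complex manifold determines the symplectic manifold $T^*M$. Uniqueness of $M$ thus leads to the well-known question, due to Eliashberg, of whether $T^*M$ determines $M$ up to diffeomorphism.

Let $\Theta_n$ be the group of oriented homotopy $n$-spheres, and $bP_{n+1}$ the subgroup of those which bound parallelizable manifolds \cite{km}. The following is due to Abouzaid \cite{ab1} for $n\equiv 1\pmod 4$ and to Ekholm, Kragh and Smith \cite{eks} in general.

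\begin{theorem}
Let $n\ge5$ be odd. A homotopy $n$-sphere which has a Lagrangian embedding in $T^*S^n$ lies in $bP_{n+1}$.
\end{theorem}

This says nothing about the Milnor spheres, that is, the elements of the cyclic groups $bP_{4k}$. These include every exotic sphere in dimensions $7$ and $11$, where $\Theta_7=bP_8=\Z/28$ and $\Theta_{11}=bP_{12}=\Z/992$. We show that cotangent bundles detect all of them. With Theorem 1, this settles Eliashberg's question for homotopy spheres of dimension $4k-1$.

\begin{theorem}
Let $M$ be an oriented homotopy sphere of dimension $n=4k-1\ge7$, and let $L\subset T^*M$ be a closed exact Lagrangian submanifold, oriented so that its projection to $M$ has degree one. Then there is an orientation-preserving diffeomorphism from $L$ to $M$.

In particular, two homotopy $n$-spheres are diffeomorphic if their cotangent bundles are symplectomorphic, or if they carry metrics with biholomorphic entire Grauert tubes.
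\end{theorem}

For example, the $15$ unoriented homotopy $7$-spheres give $15$ different symplectic structures on $S^7\times\R^7$. The entire tube of the Gromoll--Meyer sphere is diffeomorphic to the affine quadric, but is not biholomorphic to it.

Abouzaid \cite{ab2} and Kragh \cite{kr} proved that a closed exact Lagrangian in the cotangent bundle of any closed manifold projects to the base by a homotopy equivalence. Further restrictions on its smooth structure are due to Porcelli and Smith \cite{ps} and to Abouzaid, \'Alvarez-Gavela, Courte and Kragh \cite{aack}. They concern bordism classes and normal invariants, which do not see $bP_{n+1}$. As far as we know, no element of $bP_{n+1}$ had been excluded before. The nearby Lagrangian conjecture, which asks for a Hamiltonian isotopy to the zero section, has recently been disproved \cite{oai}, by a Lagrangian which is diffeomorphic to the base.

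A Milnor sphere is classified by the signature of a framed manifold which it bounds. We start from the generating function for $L$ constructed by Abouzaid, Courte, Guillermou and Kragh \cite{acgk}, and extend it so as to generate a framed manifold $W$ bounded by several copies of $L$. The main point is that $W$ has signature zero because its boundary is embedded. This is a version with boundary of the duality for Legendrian submanifolds due to Ekholm, Etnyre and Sabloff \cite{ees}, in the form it takes for generating functions \cite{fr,bst}. Since we pass to a multiple of $L$, the method does not detect the Kervaire spheres in dimensions $4k+1$, and we make no claim about them.

\section{Proof of Theorem 2}

By \cite{ab2,kr}, $L$ is a homotopy sphere and can be oriented as in the statement.

The second assertion of the theorem follows from the first. A symplectomorphism $T^*M_1\to T^*M_2$ takes $M_1$ to a Lagrangian, which is exact since it is simply connected. On an entire tube, $\rho^2$ is a strictly plurisubharmonic exhaustion whose gradient is a constant multiple of the radial vector field, and so is complete. Two such exhaustions of one Stein manifold give symplectomorphic K\"ahler forms, by Theorem 1.4.A of \cite{eg}. Hence manifolds with biholomorphic entire tubes have symplectomorphic cotangent bundles.

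We begin by reducing to the standard sphere. The cut-and-paste argument is taken from \cite{eks}, and we repeat it to keep track of orientations.

\begin{lemma}\label{cut}
For every $\Sigma\in\Theta_n$ there is a Lagrangian embedding of $L\#\Sigma$ in $T^*(M\#\Sigma)$.
\end{lemma}

{\bf Proof}

Take coordinates $q$ centred at a regular value of $L\to M$, with dual coordinates $p$. The fibre $\{q=0\}$ meets $L$ transversally in finitely many points. Some compactly supported isotopy of this fibre, generated by $X_t(p)$, moves these points onto the $p_1$-axis. The Hamiltonian $\pm\langle q,X_t(p)\rangle$, cut off in $q$, preserves the fibre and induces this isotopy on it. So we may suppose that near $q=0$ the Lagrangian $L$ is the union of the graphs of $df_i$, where $f_i=a_iq_1+O(|q|^2)$ and the $a_i$ are distinct. Cutting off the error terms in a very small ball keeps the graphs disjoint. Then $L$ is the union of the graphs of the forms $a_i\,dq_1$ over a box $(-\eta,\eta)\times D^{n-1}$.

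The sphere $\Sigma$ is obtained by gluing two discs with a diffeomorphism $\phi$ of $S^{n-1}$, which we may take to be supported in the interior of a disc $D^{n-1}$. Cutting $M$ along $\{0\}\times D^{n-1}$ and regluing by $\phi$ gives $M\#\Sigma$. The forms $a_i\,dq_1$ are invariant under ${\rm id}\times\phi$, so $L$ is reglued to an embedded Lagrangian in $T^*(M\#\Sigma)$. Each sheet acquires a connected summand $\pm\Sigma$, the sign being the local degree of the projection. These signs add up to one.

\vskip 5pt

Taking $\Sigma=-M$, it is enough to show that a Lagrangian homotopy sphere $L\subset T^*S^n$ is standard. We fix such an $L$ from now on. By Theorem 1 it lies in $bP_{n+1}$.

\vskip 5pt

{\bf Remark} This is our only use of Theorem 1, so that theorem is not needed when $n=7$ or $11$.

\vskip 5pt

We recall some facts about generating functions. Let $\pi:Y\to B$ be a smooth bundle with oriented base and fibres, and let $V$ be its vertical tangent bundle, with a metric. Let $F:Y\to\R$ be a function whose vertical gradient $\nabla^vF$ is transverse to the zero section of $V$ and does not vanish on the boundaries of the fibres. Then $W=\{\nabla^vF=0\}$ is a manifold of the same dimension as $B$. At a point of $W$ the differential of $F$ descends to a covector on $B$, and this defines a Lagrangian immersion $W\to T^*B$. We say that $F$ generates a Lagrangian submanifold if this map is a diffeomorphism onto it.

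The derivative of $\nabla^vF$ identifies the normal bundle of $W$ with $V$. Therefore
\begin{equation}\label{frame}
TW\oplus V\cong TY|_W\cong\pi^*TB\oplus V,
\end{equation}
and a stable framing of $B$ induces a stable framing, and an orientation, of $W$. We always give $S^n$ the stable framing which extends over the ball.

It is proved in \cite{acgk} that a closed exact Lagrangian in $T^*S^n$ has null-homotopic stable Gauss map, and consequently has a generating function of tube type. We use this in the following form. There is a smooth function $F:S^n\times\R^N\to\R$, written $F(q,x)=F_q(x)$, with three properties.

$(i)$ $F=x_1$ outside a compact set.

$(ii)$ Zero is a regular value of every $F_q$. For large $A$, the integral homology of the pair $(\{F_q\le0\},\{F_q\le-A\})$ is $\Z$ in one degree $d$, and zero in all others.

$(iii)$ The restriction of $F$ to $\{F<0\}$ generates $L$.

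(If a term $g(q,x_2,\dots,x_N)$ is allowed in $(i)$, it can be absorbed into the coordinate $x_1$.)

By $(i)$ we can regard $F$ as a function on $S^n\times\R\times S^{N-1}$, where $x_1$ is the coordinate on $\R$. Put $Y=\{-A\le F\le0\}$. This is a smooth bundle over $S^n$ with compact fibres, whose fibrewise boundary consists of
$$\p_-Y=\{F=-A\}=S^n\times\{-A\}\times S^{N-1},\qquad \p_+Y=\{F=0\}.$$
Identify $\R\times S^{N-1}$ with $\R^N\setminus0$ by polar coordinates, and fill in $\p_-Y$ with $S^n\times D^N$. We obtain a bundle $\overline Y\subset S^n\times\R^N$ of compact domains with smooth boundary.

\begin{lemma}\label{stab}
We may assume that $d\ge2n$ and $N\ge3d$, and that the fibres of $\overline Y$ are homotopy equivalent to $S^d$ and have simply connected boundary.
\end{lemma}

{\bf Proof}

We stabilize as in \cite{acgk}. Write $F=x_1+e(q,x)$, and let $Q(u)=-|u_-|^2+|u_+|^2$ on $\R^a\times\R^b$. Choose $R$ with $2R>\sup|e|$, and a compactly supported function $\chi(u)$ with $\chi=1$ for $|u|\le R$ and $|\nabla\chi|\le1$. Set
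$$F'=x_1+Q(u)+\chi(u)e(q,x).$$
This satisfies $(i)$ when $x_1+Q(u)$ is taken as the first coordinate. We have $\langle\nabla_uF',\nabla Q\rangle>0$ for $u\ne0$. So the fibrewise critical points of $F'$ are those of $F$, with the same values, and $(iii)$ holds.

Let $q$ be a regular value of $L\to S^n$, so that $F_q$ is a Morse function on $\{F_q\le0\}$. The field $(\nabla_xF'_q,\nabla Q)$ is gradient-like for $F'_q$, and its bounded trajectories lie in $\{u=0\}$. The Morse complex of $F'_q$ below the level zero is therefore that of $F_q$, shifted by $a$. So $(ii)$ holds with $d+a$ in place of $d$.

Take $a\ge2n$, and then $b\ge3$ so large that the new values satisfy $N\ge3d$. The new fibre $\overline Y_q$ is built from a ball by attaching handles of index between $3$ and $N-3$. Hence it and its boundary are simply connected. It has the homology of $S^d$ by $(ii)$, so it is homotopy equivalent to $S^d$.

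\vskip 5pt

We keep this $F$, and give $L$ the stable framing (\ref{frame}).

\begin{lemma}\label{null}
The framed manifold $L$ bounds a compact framed manifold $P$.
\end{lemma}

{\bf Proof}

Let $[L]\in\pi^s_n$ be the framed bordism class. Since $L\in bP_{n+1}$, this class lies in the image of the $J$-homomorphism, see \cite{km}, \S4.

The field $\nabla^vF$ on $Y$ extends over $\overline Y$ with one further zero in each fibre, a source at the centre of $D^N$. It points outwards along the boundaries of the fibres. By the parametrized Poincar\'e--Hopf theorem its zero set, framed as in (\ref{frame}), represents the Becker--Gottlieb transfer \cite{bg}
$$t:S^n\to Q(\overline Y_+)\to Q(S^0).$$
Here $Q(\cdot)$ stands for $\Omega^\infty\Sigma^\infty$. The sources form a copy of $S^n$ with its bounding framing, so the class of $t$ in $\pi^s_n$ is $[L]$.

Now we use the index theorem of Dwyer, Weiss and Williams \cite{dww}. For a smooth bundle whose fibres are compact and have free integral homology, it says that the composition of $t$ with the unit map $Q(S^0)\to K(\Z)$ is homotopic to the alternating sum of the classifying maps of the local systems $H_i(\overline Y_q;\Z)$. Over $S^n$ these local systems are trivial. So $[L]$ maps to zero in $K_n(\Z)$. Quillen \cite{qu} proved that for $n=4k-1$ the map $\pi^s_n\to K_n(\Z)$ is injective on the image of $J$. Hence $[L]=0$.

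\vskip 5pt

It remains to find the signature of $P$. We shall compare $P$ with a manifold which itself comes from a generating function. The next lemma provides the bundle on which that function will be defined. It is a form of the known rational computation of Waldhausen's space of tubes \cite{wa}.

\begin{lemma}\label{ext}
There is an integer $m\ge1$ with the following property. If $B$ is $S^{n+1}$ with the interiors of $m$ disjoint balls removed, then there is a smooth bundle $Y_B\to B$ which restricts to $Y$ over each component of $\p B$, identified with $S^n$ so as to preserve orientation.
\end{lemma}

{\bf Proof}

It suffices to show that $Y$ becomes trivial when pulled back by a map $S^n\to S^n$ of some positive degree $m$. For then $m$ times its class in $\pi_n(B{\rm Diff}(Y_q))$ is zero, and this is the obstruction to the extension. In the rest of the proof we pull back by such maps freely.

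Fibrations over $S^n$ with fibre $S^d$ are classified by the finite group $\pi^s_{n-1}$. So we may assume that there is a fibre homotopy equivalence $S^n\times S^d\to\overline Y$. Since $N>2d+n$, general position makes it a fibrewise embedding into the interior. Its normal bundle is stably trivial, as $\overline Y\subset S^n\times\R^N$, and has rank $N-d>n+d$. It is therefore trivial, and we obtain a fibrewise embedding of $S^n\times S^d\times D^{N-d}$ in the interior of $\overline Y$.

By Lemma \ref{stab} and excision, the closure of the complement is a bundle of simply connected $h$-cobordisms on $X=S^d\times S^{N-d-1}$. It is classified by an element of $\pi_{n-1}{\cal C}(X)$, where ${\cal C}(X)$ is the group of diffeomorphisms of $X\times[0,1]$ fixing $X\times0$. We have $\dim X\ge\max(2n+7,3n+4)$, and $X$ is $(2n-1)$-connected. By Igusa's stability theorem \cite{ig} and the stable parametrized $h$-cobordism theorem \cite{wjr},
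$$\pi_{n-1}{\cal C}(X)\cong\pi_{n+1}{\rm Wh}^{\rm Diff}(X)\cong\pi_{n+1}{\rm Wh}^{\rm Diff}({\rm pt}).$$
Rationally the last group is $K_{4k}(\Z)\otimes\Q$, which vanishes by Borel's theorem \cite{bo}; see also \cite{fh}. So after one more pull-back the bundle $\overline Y$ is trivial.

Finally, $Y$ is the complement of a tubular neighbourhood of a section of $\overline Y$. Since $\pi_n(S^d)=0$, the section is isotopic to a constant one. By isotopy extension and the uniqueness of tubular neighbourhoods, $Y$ is trivial as well.

\vskip 5pt

Frame $B$ as a subset of $S^{n+1}$, and write $Y_B$ as a product over a collar of $\p B$. Extend $F$ to a function $Y_B\to[-A,0]$ which is independent of the collar coordinate near $\p B$. We require that $F^{-1}(-A)=\p_-Y_B$ and $F^{-1}(0)=\p_+Y_B$, and that $\nabla^vF\ne0$ on these sets. The conditions are convex, so they can be met using a partition of unity.

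By multijet transversality, after a small perturbation in the interior we may assume three more things. The field $\nabla^vF$ is transverse to zero, with zero set $W$. The immersion $W\to T^*B$ has only transverse double points. And $F$ takes different values at the two preimages of each double point.

By (\ref{frame}), $W$ is a compact framed $4k$-manifold whose boundary is $m$ copies of the framed manifold $L$. Because $L$ is embedded, there are no double points over a neighbourhood of $\p B$.

\begin{lemma}\label{sig}
The signature of $W$ is zero.
\end{lemma}

{\bf Proof}

Let $Y^\circ=Y_B\setminus(\p_-Y_B\cup\p_+Y_B)$. Compose $F$ with an increasing diffeomorphism $(-A,0)\to\R$ which is the identity near $F(W)$, to obtain a proper function $G:Y^\circ\to\R$. On the fibre product $Z=Y^\circ\times_BY^\circ$ define
$$\delta(x,y)=G(x)-G(y),\qquad s(x,y)=(y,x).$$
Then $\delta\circ s=-\delta$. The manifold $Z$ is oriented and has dimension $2j$, where $j=2k+N$.

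Identify the ends of $Y^\circ$, over $B$, with half-cylinders on $\p_\pm Y_B$ on which $G$ is the coordinate. Choose a vertical metric and a connection which are products on these cylinders. Choose them, and a metric on $B$, to be products near $\p B$ too. This gives a complete metric on $Z$. The gradient of $\delta$ is tangent to $\p Z$, and its norm is at least $1$ outside a compact set. So Morse theory applies to $\delta$ in the usual way.

A point $(x,y)$ is critical for $\delta$ exactly when $x$ and $y$ lie in $W$ and have the same image in $T^*B$. The critical set thus consists of the diagonal copy of $W$, on which $\delta=0$, and finitely many points coming from the double points. The latter are nondegenerate, have $\delta\ne0$, and lie in the interior of $Z$. Choose $0<\epsilon<C$ so that $\epsilon<|\delta|<C$ at these points, and so that $|\delta|<C$ at all fibrewise critical points of $\delta$.

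For regular values $a<b$ put
$$H_i(a,b)=H_i(\{\delta\le b\},\{\delta\le a\};\R).$$
Let $\alpha\in H_i(a,b)$ and $\beta\in H_{2j-i}(-b,-a)$. Then $s_*\beta$ is a class of the pair $(\{\delta\ge a\},\{\delta\ge b\})$. Push the boundary of $\alpha$ into $\{\delta<a\}$ and that of $s_*\beta$ into $\{\delta>b\}$. Each chain then misses the boundary of the other, and we have an intersection number
$$\langle\alpha,\beta\rangle=\alpha\cdot s_*\beta.$$
We need three facts about these groups.

\vskip 5pt

$(a)$ {\em $H_j(-\epsilon,\epsilon)\cong H_{2k}(W;\R)$, and up to one overall sign $\langle\ ,\ \rangle$ corresponds to the intersection form of $W$.}

In local coordinates write $x=(q,u+w)$ and $y=(q,u-w)$, and put $\zeta=\nabla^vF(q,u)$. Near the diagonal copy of $W$,
$$\delta=2\,\zeta\cdot w+O(|w|^3).$$
The pair $(\zeta,w)$ identifies the normal bundle of $W$ in $Z$ with $V\oplus V$. So $W$ is a nondegenerate critical manifold, with negative and positive bundles $\nu_\mp=\{w=\mp\zeta\}$ of rank $N$. Orient both by projecting to $\zeta\in V$. The Thom isomorphism takes a cycle $c$ in $W$ to the disc bundle $D(\nu_-|_c)$, and this gives the stated isomorphism.

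The involution $s$ fixes $W$ and acts by $(\zeta,w)\mapsto(\zeta,-w)$. It therefore carries $\nu_-$ to $\nu_+$ and preserves their orientations. By (\ref{frame}), the orientation of $TW\oplus\nu_-\oplus\nu_+$ differs from that of $Z$ by a sign which depends only on the dimensions. Hence, for $2k$-cycles $c$ and $c'$,
$$D(\nu_-|_c)\cdot s\,D(\nu_-|_{c'})=D(\nu_-|_c)\cdot D(\nu_+|_{c'})=\pm\,c\cdot c',$$
with the same sign on every component of $W$.

\vskip 5pt

$(b)$ {\em The pairing of $H_{j+1}(\epsilon,C)$ with $H_{j-1}(-C,-\epsilon)$ is perfect.}

In $\{\epsilon\le\delta\le C\}$ there are finitely many critical points. All of them are nondegenerate and none lies on $\p Z$. The first group is computed by the Morse complex of $\delta$ on this set. After applying $s$, the second is computed by the Morse complex of $-\delta$ on the same set. These complexes are dual, the descending and ascending discs being dual bases for the intersection pairing.

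\vskip 5pt

$(c)$ {\em $H_j(-C,C)=0$.}

On the levels $\delta=\pm C$ the vertical gradient of $\delta$ is bounded away from zero and the horizontal gradient is bounded. So vector fields on $B$ have bounded lifts tangent to these levels, and the pair $(\{\delta\le C\},\{\delta\le-C\})$ is locally trivial over $B$. On the fibre over $q$, $\delta$ is the sum of the functions $G_q$ and $-G_q$ of separate variables. By the K\"unneth formula the homology of the fibre pair is
$$H_*(Y_q,\p_-Y_q;\R)\otimes H_*(Y_q,\p_+Y_q;\R).$$
By $(ii)$ and Lefschetz duality, this is $\R$ in degree $d+(N-d)=N$ and zero in all others. As $B$ is simply connected, the Leray--Serre spectral sequence gives $H_j(-C,C)\cong H_{2k}(B;\R)$. This vanishes, because $B$ has homology only in degrees $0$ and $n$.

\vskip 5pt

Now consider the connecting homomorphisms
$$H_{j+1}(\epsilon,C)\stackrel{\p'}{\longrightarrow}H_j(-\epsilon,\epsilon)\stackrel{\p''}{\longrightarrow}H_{j-1}(-C,-\epsilon).$$
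The map $\p'$ factors through $H_{j+1}(\epsilon,C)\to H_j(-C,\epsilon)$, which is onto by $(c)$. The image of $H_j(-C,\epsilon)$ in $H_j(-\epsilon,\epsilon)$ is the kernel of $\p''$. So ${\rm im}\,\p'=\ker\p''$; call this subspace $I$.

Let $\alpha\in H_{j+1}(\epsilon,C)$ and $\beta\in H_j(-\epsilon,\epsilon)$. In general position the chains $\alpha$ and $s_*\beta$ meet in a compact $1$-chain. Counting its boundary points gives
$$\langle\p'\alpha,\beta\rangle=\pm\langle\alpha,\p''\beta\rangle.$$
By $(b)$, $\beta$ is orthogonal to ${\rm im}\,\p'$ if and only if $\p''\beta=0$. That is, $I^\perp=I$. A real symmetric form which has such a subspace has signature zero, and the lemma follows from $(a)$.

\vskip 5pt

{\bf Remark} A double point of $L$ would give critical points of $\delta$ on $\p Z$, and $(b)$ could then fail. This has to be so, since every homotopy $7$-sphere has a Lagrangian immersion in $T^*S^7$.

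\vskip 5pt

We can now finish the proof of Theorem 2. Glue $m$ copies of the manifold $P$ of Lemma \ref{null}, with reversed orientation, to the boundary of $W$. The framings match, so the result is a closed stably parallelizable $4k$-manifold. Its signature is zero by Hirzebruch's theorem. The gluing is along homotopy spheres, so signatures add, and by Lemma \ref{sig}
$$m\,{\rm sign}(P)={\rm sign}(W)=0.$$
Thus $L$ bounds a stably parallelizable manifold of dimension $4k\ge8$ and signature zero. By Theorem 7.5 of \cite{km}, $L$ is $h$-cobordant to $S^n$, and hence diffeomorphic to it.

\begin{thebibliography}{99}

\bibitem{ab1} M. Abouzaid, Framed bordism and Lagrangian embeddings of exotic spheres, {\em Ann. of Math.} 175 (2012), 71--185.

\bibitem{ab2} M. Abouzaid, Nearby Lagrangians with vanishing Maslov class are homotopy equivalent, {\em Invent. Math.} 189 (2012), 251--313.

\bibitem{aack} M. Abouzaid, D. \'Alvarez-Gavela, S. Courte and T. Kragh, Normal invariant of nearby Lagrangians via twisted derivative, preprint.

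\bibitem{acgk} M. Abouzaid, S. Courte, S. Guillermou and T. Kragh, Twisted generating functions and the nearby Lagrangian conjecture, {\em Duke Math. J.} 174 (2025); arXiv:2011.13178.

\bibitem{agu} R. Aguilar, Symplectic reduction and the homogeneous complex Monge--Amp\`ere equation, {\em Ann. Global Anal. Geom.} 19 (2001), 327--353.

\bibitem{bg} J. Becker and D. Gottlieb, The transfer map and fiber bundles, {\em Topology} 14 (1975), 1--12.

\bibitem{bo} A. Borel, Stable real cohomology of arithmetic groups, {\em Ann. Sci. \'Ecole Norm. Sup.} 7 (1974), 235--272.

\bibitem{bst} F. Bourgeois, J. Sabloff and L. Traynor, Lagrangian cobordisms via generating families: construction and geography, {\em Algebr. Geom. Topol.} 15 (2015), 2439--2477.

\bibitem{bh} D. Burns and R. Hind, Symplectic geometry and the uniqueness of Grauert tubes, {\em Geom. Funct. Anal.} 11 (2001), 1--10.

\bibitem{dww} W. Dwyer, M. Weiss and B. Williams, A parametrized index theorem for the algebraic $K$-theory Euler class, {\em Acta Math.} 190 (2003), 1--104.

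\bibitem{ees} T. Ekholm, J. Etnyre and J. Sabloff, A duality exact sequence for Legendrian contact homology, {\em Duke Math. J.} 150 (2009), 1--75.

\bibitem{eks} T. Ekholm, T. Kragh and I. Smith, Lagrangian exotic spheres, {\em J. Topol. Anal.} 8 (2016), 375--397.

\bibitem{eg} Y. Eliashberg and M. Gromov, Convex symplectic manifolds, {\em Proc. Sympos. Pure Math.} 52, Part 2 (1991), 135--162.

\bibitem{fh} F. T. Farrell and W. C. Hsiang, On the rational homotopy groups of the diffeomorphism groups of discs, spheres and aspherical manifolds, {\em Proc. Sympos. Pure Math.} 32, Part 1 (1978), 325--337.

\bibitem{fr} D. Fuchs and D. Rutherford, Generating families and Legendrian contact homology in the standard contact space, {\em J. Topol.} 4 (2011), 190--226.

\bibitem{gm} D. Gromoll and W. Meyer, An exotic sphere with nonnegative sectional curvature, {\em Ann. of Math.} 100 (1974), 401--406.

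\bibitem{gs} V. Guillemin and M. Stenzel, Grauert tubes and the homogeneous Monge--Amp\`ere equation, {\em J. Differential Geom.} 34 (1991), 561--570.

\bibitem{ig} K. Igusa, The stability theorem for smooth pseudoisotopies, {\em $K$-Theory} 2 (1988), 1--355.

\bibitem{km} M. Kervaire and J. Milnor, Groups of homotopy spheres I, {\em Ann. of Math.} 77 (1963), 504--537.

\bibitem{kr} T. Kragh, Parametrized ring-spectra and the nearby Lagrangian conjecture, with an appendix by M. Abouzaid, {\em Geom. Topol.} 17 (2013), 639--731.

\bibitem{ls} L. Lempert and R. Sz\H{o}ke, Global solutions of the homogeneous complex Monge--Amp\`ere equation and complex structures on the tangent bundle of Riemannian manifolds, {\em Math. Ann.} 290 (1991), 689--712.

\bibitem{oai} OpenAI, A counterexample to the nearby Lagrangian conjecture, preprint (2026), github.com/openai/math.

\bibitem{ps} N. Porcelli and I. Smith, Bordism of flow modules and exact Lagrangians, preprint (2024).

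\bibitem{qu} D. Quillen, Letter from Quillen to Milnor on ${\rm Im}(\pi_iO\to\pi_i^s\to K_i\Z)$, {\em Lecture Notes in Math.} 551, Springer (1976), 182--188.

\bibitem{szo} R. Sz\H{o}ke, Complex structures on tangent bundles of Riemannian manifolds, {\em Math. Ann.} 291 (1991), 409--428.

\bibitem{wa} F. Waldhausen, Algebraic $K$-theory of spaces, a manifold approach, {\em CMS Conf. Proc.} 2, Part 1 (1982), 141--184.

\bibitem{wjr} F. Waldhausen, B. Jahren and J. Rognes, {\em Spaces of PL Manifolds and Categories of Simple Maps}, Ann. of Math. Studies 186, Princeton (2013).

\end{thebibliography}

\end{document}
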